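\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Z{\mathbb Z}
\def\cT{\mathcal T}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cZ{\mathcal Z}\def\one{\mathbf 1}
\def\eps{\varepsilon}\def\d{\mathrm d}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{assG}{Assumption G}
\newtheorem*{assDa}{Assumption D1}
\newtheorem*{assDb}{Assumption D2}
\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Fluctuations of the range of tree-indexed random walks]{Fluctuations of the range of tree-indexed random walks in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
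A random walk on $\Z^d$ indexed by a critical Galton--Watson tree with $n$ vertices visits about $cn$ sites when $d\ge5$. We determine the fluctuations around this law of large numbers in all these dimensions. They are Gaussian and asymptotically independent of the genealogy for $d\ge 6$, of order $\sqrt n$ if $d\ge7$ and $\sqrt{n\log n}$ if $d=6$. For $d=5$ they have order $n^{3/4}$, and the limit is a renormalized self-intersection local time of the Brownian snake. The proof treats the overlap of two consecutive parts of the tree as a chronological height, which is read on the ladder process of the Lukasiewicz path.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and presentation of results}

\subsection{Tree-indexed random walks}
Let $T_n$ be a Galton--Watson tree with offspring distribution $\mu$ conditioned to have $n$ vertices, where $n$ ranges over the values for which this makes sense. Attach to the edges independent steps with law $\theta$ on $\Z^d$, and let $V(u)$ be the sum of the steps between the root and $u$. The \emph{range} is
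\[ R_n=\#\{V(u):u\in T_n\}. \]
Its first order was found by Le Gall and Lin~\cite{LL1,LL2}, see also~\cite{Zhu}. Under moment assumptions, $R_n$ has order $n^{d/4}$ for $d\le3$ and $n/\log n$ for $d=4$, and $R_n/n$ tends to a constant $c>0$ for $d\ge5$. We solve the second order problem, which is to find the size and the limit law of $R_n-cn$, for every $d\ge5$. The first assumption below concerns the genealogy and the other two the displacements.

\begin{assG} The law $\mu$ has mean one, variance $\sigma^2>0$ and finite moments of all orders. \end{assG}
\begin{assDa} The support of $\theta$ is not contained in an affine hyperplane. \end{assDa}
\begin{assDb} The law $\theta$ is centered with finite covariance matrix $Q$, and the differences of points of its support generate $\Z^d$. \end{assDb}

Note that D2 implies D1. Let $H_n(t)$ be $n^{-1/2}$ times the height of the $\lfloor nt\rfloor$th vertex of $T_n$ in depth-first order. By~\cite{Aldous,Duq} we have $H_n\Rightarrow 2\mathbf e/\sigma$, where $\mathbf e$ is the normalized Brownian excursion.

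\subsection{The Gaussian regime}
In high dimension no moment assumption on the steps is needed.

\begin{theorem}\label{thm:A}
Let $d\ge7$ and assume G and D1. There is $\gamma\in(0,\infty)$ such that
\[ \Big(\frac{R_n-cn}{\sqrt n},H_n\Big)\Rightarrow\big(\gamma\mathcal N,2\mathbf e/\sigma\big), \]
where $\mathcal N$ is standard Gaussian and independent of $\mathbf e$.
\end{theorem}

The next result shows that the condition $d\ge7$ cannot be improved.

\begin{theorem}\label{thm:B}
Let $d=6$ and assume G and D2. Then the conclusion of Theorem~\ref{thm:A} holds with $\sqrt{n\log n}$ in place of $\sqrt n$.
\end{theorem}

\subsection{Dimension five}
Put $\rho_\infty(s,t)=\frac2\sigma(\mathbf e_s+\mathbf e_t-2\min_{[s,t]}\mathbf e)$. Given $\mathbf e$, let $W$ be the head of the Brownian snake, that is, Brownian motion with covariance $Q$ indexed by the tree $([0,1],\rho_\infty)$. Let $p_\delta$ be the centered Gaussian density with covariance $\delta Q$. For $0<a<b\le\infty$ set
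\begin{equation}\label{eq:beta}
\beta(a,b)=\lim_{\delta\to0}\iint_{s<t}\one(a<\rho_\infty(s,t)\le b)\,p_\delta(W_s-W_t)\,\d s\,\d t .
\end{equation}
This limit exists by Lemma~\ref{lem:beta}.

\begin{theorem}\label{thm:C}
Let $d=5$ and assume G and D2. There is a constant $C_*$ such that $\beta(\eps,\infty)-C_*\eps^{-1/2}$ converges in probability as $\eps\to0$. The limit $\Lambda$ is not constant, and
\[ \Big(\frac{R_n-cn}{n^{3/4}},H_n\Big)\Rightarrow\big(-c^2\Lambda,2\mathbf e/\sigma\big). \]
\end{theorem}

\subsection{Earlier work}
The closest result that we know is due to Bai and Hu~\cite{BH}. They consider geometric offspring and Kesten's infinite tree explored in depth-first order, and obtain linear variance for $d>8$ and a central limit theorem for $d>16$. Remark~\ref{rk:stat} gives the infinite volume version of Theorem~\ref{thm:A}, again for $d\ge7$. The range is an additive functional of the labelled tree, but its toll is neither local nor small on large trees, so the central limit theorems of Janson~\cite{Janson} do not apply.

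For an ordinary random walk, the three regimes above occur for $d\ge4$, $d=3$ and $d=2$ respectively~\cite{JO,JP,LG}. In the continuum, Rosen~\cite{Rosen} showed that self-intersections of super-Brownian motion can be renormalized up to dimension five, while dimension six requires a logarithmic normalization.

\subsection{Comments on the proof}
The classical method~\cite{JO,LG} cuts time into blocks and shows that the overlaps between blocks are negligible. For trees they are not. Two consecutive depth-first blocks of length $\ell$ are glued along an ancestral line with length of order $\sqrt\ell$, so in every dimension one must expect an overlap of the same order as the Gaussian fluctuations.

We resolve this with the idea behind the work of Schertzer and Simatos on Crump--Mode--Jagers forests~\cite{SS2}, see also~\cite{SS1} and, for the genealogy alone,~\cite{LGLJ}. A quantity accumulated along an ancestral line, in their case the chronological height, can be studied as one more coordinate of the ladder process of the reversed Lukasiewicz path. Here that quantity is the overlap. It turns out to be almost proportional to the ladder height, which counts the trees grafted in the gluing. Hence the range of a forest becomes almost additive after subtracting a multiple of its number of trees (Section~\ref{sec:spine}).

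For $d=6$ all scales contribute equally, and we must show that distant scales are asymptotically uncorrelated. For this we adapt the perturbation argument of~\cite[Section~5]{SS2}, in which the original and perturbed paths leave a valley at the same time (Section~\ref{sec:decor}). The stationary infinite tree that we use comes from~\cite{LL1}.

\subsection{Beyond these assumptions}
We do not treat $d=4$, where the range is sublinear, and we have not optimized the moment condition in G. Simple random walk is covered by Theorem~\ref{thm:A}. Since it is periodic, Theorems~\ref{thm:B} and~\ref{thm:C} cover only its lazy versions.

\section{Notation and set-up}

\subsection{Notation}
Throughout, $d\ge5$ and G and D1 hold, and D2 holds if $d\le6$. Put
\[ d_*=d\wedge7,\qquad \nu=3-d_*/2\in\{\tfrac12,0,-\tfrac12\}, \]
and let $\phi_n$ be $n^{3/4}$, $\sqrt{n\log n}$ or $\sqrt n$ according as $d=5$, $d=6$ or $d\ge7$. The letter $p$ in $\|\cdot\|_p$ is an arbitrary integer $p\ge2$. Constants in $\lesssim$ may depend on $\mu,\theta,p$. We write $\bar X=X-\E X$.

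Let $Y$ be a sum of $m$ independent steps with arbitrary fixed signs. Fourier inversion gives (see~\cite[Section~7]{Spitzer})
\begin{equation}\label{eq:conc}
\sup_z\P(Y=z)\lesssim(1+m)^{-d_*/2}.
\end{equation}
Under D2 we have $|\hat\theta(t)|\le e^{-c_0|t|^2}$ on $[-\pi,\pi]^d$ for some $c_0>0$, and so
\begin{equation}\label{eq:grad}
\sup_z|\P(Y=z)-\P(Y=z+y)|\lesssim|y|\,(1+m)^{-(d+1)/2}.
\end{equation}

\subsection{Lukasiewicz path and ladder process}
Under $\P$, the \emph{sticks} $\omega_j=(\xi_j,\eta_j)$, $j\in\Z$, are i.i.d.\ with law $\mu\otimes\theta$. Let $S_0=0$ and $S_{j+1}-S_j=\xi_j-1$. The parent of $j$ is the largest $i<j$ with $S_i\le S_j$. This defines a shift-invariant tree $\cT$ on $\Z$, listed in depth-first order, in which $j$ has $\xi_j$ children. The edge from $j$ to its parent carries the step $\eta_j$, and $V(0)=0$. We write $u\sim v$ when $V(u)=V(v)$. The graph distance is $\rho$, and $B(u,r)$ is the closed ball.

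For an interval $I\subset\Z$ let $\cF(I)$ be the induced forest. It depends only on the sticks in $I$. For $I=[a,b)$ put $S(I)=S_b-S_a$. The number of trees of $\cF(I)$ is $t(I)=1+S_a-\min_{j\in I}S_j$, with $t(\emptyset)=0$.

The ancestors $0=x_0>x_1>\cdots$ of $0$ are given by the weak ladder times of the reversed walk. The ladder height increment $Z_j=S_{x_{j-1}}-S_{x_j}$ is the number of children of $x_j$ to the right of $x_{j-1}$. For $j\ge1$, the $j$th \emph{bead} consists of $x_j$ and the subtrees rooted at its children other than $x_{j-1}$, with their order and steps. Bead $0$ is the subtree rooted at $0$. We count it as a right subtree and put $Z_0=1$. The right subtrees, in order, are the trees of $\cF([0,\infty))$.

We use the following description of the ladder process, see~\cite[Section~2.2]{SS2} and~\cite{DLG}. The beads are independent, and identically distributed for $j\ge1$. Such a bead has $l$ left and $z$ right subtrees with probability $\mu(l+z+1)$, and these subtrees are independent copies of the unconditioned Galton--Watson tree $\tau$.

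Let $\P_n=\P(\cdot\mid S_n=-1)$. By the cycle lemma, under $\P_n$ exactly one cyclic shift of $(\omega_0,\dots,\omega_{n-1})$ lists a tree. This tree has the law of $T_n$, and each fixed index corresponds to a uniform vertex of it. We identify $T_n$ with this list of sticks. The local limit theorem gives three standard facts.
\begin{enumerate}
\item[(L1)] $\P(|\tau|=n)\asymp n^{-3/2}$ for admissible $n$.
\item[(L2)] The probability that $w$ independent copies of $\tau$ have total size $m\ge1$ is $\frac wm\P(S_m=-w)\lesssim1/m$, uniformly in $w$.
\item[(L3)] For $x<1$, the law of $\lfloor xn\rfloor$ given sticks under $\P_n$ has a density with respect to their law under $\P$. It is a function of their total increment divided by $\sqrt n$, and this function converges uniformly to a bounded continuous one.
\end{enumerate}

\subsection{Volumes and coincidences}
Let $J_\ell$ be the first $j\ge1$ whose bead has a right subtree with more than $\ell$ vertices. By (L1), it is geometric with parameter of order $\ell^{-1/2}$.

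\begin{lemma}\label{lem:vol}
We have $\|\#\{v:\rho(0,v)=r\}\|_p\lesssim1+r$ and $\|\max_{0\le u\le\ell}\rho(0,u)\|_p\lesssim\sqrt\ell$.
\end{lemma}

\begin{proof}
The $i$th generation of $\tau$ has mean $1$ and $p$th moment $\lesssim(1+i)^{p-1}$. So the beads $0,\dots,r$ make independent contributions to the sphere, each with mean $\lesssim1$ and $p$th moment $\lesssim(1+r)^{p-1}$. Rosenthal's inequality gives the first bound.

The last common ancestor of $0$ and $\ell$ is within distance $J_\ell$ of $0$. Its distance to $\ell$ is bounded in the same way, using the left subtrees along the ancestral line of $\ell$. Thus $\|\rho(u,v)\|_p\lesssim|u-v|^{1/2}$, and dyadic chaining with $p>2$ gives the second bound.
\end{proof}

For $B\subset\Z$, let $N_k(B)$ be the number of $(u,v)\in B^2$ with $u\sim v$ and $\rho(u,v)>k/2$.

\begin{lemma}\label{lem:coinc}
For $r\ge k\ge1$ and $j\ge0$ we have $\|N_k(B(x_j,r))\|_p\lesssim r^4k^{-d_*/2}$. For $\ell\ge k^2$,
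\begin{equation}\label{eq:Nint}
\Big\|N_k\Big(\bigcup_{0\le u\le\ell}B(u,k)\Big)\Big\|_p\lesssim\ell^2k^{-d_*/2}.
\end{equation}
\end{lemma}

\begin{proof}
The law of $B(x_j,r)$ does not depend on $j>r$, and $B(x_j,r)\subset B(0,j+r)$. So it suffices to treat $B=B(0,r)$.

Fix the tree and $u_1,\dots,u_{2p}\in B$ with $\rho(u_{2i-1},u_{2i})>k/2$ for all $i$. Put $r_1=k$ and $r_i=k\wedge\min_{l<i}\rho(u_i,u_l)$. We claim that
\begin{equation}\label{eq:power}
\P(u_{2i-1}\sim u_{2i}\text{ for all }i\mid\cT)\lesssim\prod_{i=1}^{2p}(1+r_i)^{-d_*/4}.
\end{equation}
Cut the subtree spanned by the $u_i$ at these vertices and at its branch points. This gives at most $4p$ segments, and the event is a linear system in their independent displacements. Choose a basis of the columns of this system greedily, in decreasing order of length. The displacements of the basis segments are determined by the others. By~\eqref{eq:conc}, the probability is $\lesssim\prod(\text{length})^{-d_*/2}$, with the product over basis segments.

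For $1\le s\le k/(8p)$, contract the segments shorter than $s$. Each contracted class has diameter less than $4ps\le k/2$. Let $c(s)$ be the number of classes containing some $u_i$, so that $c(s)\ge\#\{i:r_i\ge8ps\}$. The $p$ pairs define a graph on these classes in which every class is joined to another one. The uncontracted columns have rank $c(s)$ minus the number of components of this graph, which is at least $c(s)/2$. By the greedy choice, this rank is the number of basis segments of length at least $s$. Integrating against $\d s/s$ gives $\prod(\text{length})\gtrsim\prod_i(1+r_i)^{1/2}$, which proves~\eqref{eq:power}.

Let $w(u,v)=(1+\rho(u,v))^{-d_*/4}$. For $i\ge2$, the $i$th factor in~\eqref{eq:power} is at most $(2r/k)^{d_*/4}\sum_{l<i}w(u_i,u_l)$. Expanding gives a sum over trees $\mathsf t$ on $\{1,\dots,2p\}$. With $\Theta(u)=\sum_{v\in B}w(u,v)$, each of them satisfies Sidorenko's inequality~\cite{Sid}
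\[ \sum_{u_1,\dots,u_{2p}\in B}\ \prod_{\{i,l\}\in\mathsf t}w(u_i,u_l)\le\sum_{u\in B}\Theta(u)^{2p-1}. \]
(Apply H\"older's inequality to the stationary $\mathsf t$-indexed Markov chain with kernel $w(u,v)/\Theta(u)$.) Now $\Theta(u)\le\Theta'(u):=\sum_{v\in B(u,2r)}w(u,v)$. By shift invariance and Lemma~\ref{lem:vol},
\[ \E\sum_{u\in B}\Theta'(u)^{2p-1}=\E\big[|B|\,\Theta'(0)^{2p-1}\big]\lesssim r^{2+(2-d_*/4)(2p-1)}. \]
Collecting the factors gives $\E N_k(B)^p\lesssim(r^4k^{-d_*/2})^p$. For~\eqref{eq:Nint}, split according to the dyadic size of $\ell^{-1/2}\max_{0\le u\le\ell}\rho(0,u)$ and use Lemma~\ref{lem:vol} and H\"older's inequality.
\end{proof}

\section{Spine decomposition of the range}\label{sec:spine}

\subsection{Scales}
For $u\in I$, let $\mathsf r^I(u)$ be the distance from $u$ to the nearest $v<u$ that lies in the same tree of $\cF(I)$ and satisfies $v\sim u$. It is $\infty$ if there is no such $v$. Put
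\[ R(I)=\#\{u\in I:\mathsf r^I(u)=\infty\},\qquad R^K(I)=\#\{u\in I:\mathsf r^I(u)>K\}. \]
Thus $R(I)$ is the sum of the ranges of the trees of $\cF(I)$, and $R(T_n)=R_n$. For an integer $k\ge1$ let
\[ f_k^I(u)=\one(k/2<\mathsf r^I(u)\le k),\quad D_k(I)=\sum_{u\in I}f^I_k(u),\quad f_k=f_k^\Z,\quad m_k=\E f_k(0). \]
Let $\cK(K)$ be the set of positive integers of the form $\lfloor K/2^i\rfloor$, $i\geq0$. Then $R^K(I)=|I|-\sum_{k\in\cK(K)}D_k(I)$.

Finally let $c_K=\P(\mathsf r^\Z(0)>K)$ and $c=\lim_K c_K$. This is the constant in the three theorems. By Lemma~\ref{lem:vol} and~\eqref{eq:conc},
\begin{equation}\label{eq:mk}
m_k\lesssim k^{\nu-1},\qquad c_K-c\lesssim K^{\nu-1},
\end{equation}
and $\#\{v:v\sim0\}$ has finite mean. Shift invariance then gives $c=\E[1/\#\{v:v\sim0\}]>0$.

\subsection{The overlap as a chronological height}
For $-\infty\le a\le0\le b<\infty$ define
\[ X_k(a,b)=\sum_{0\le u<b}\big(f_k^{[a,b)}(u)-f_k^{[0,b)}(u)\big). \]
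Let $G(a,b)$ be the number of roots of $\cF([0,b))$ whose parent lies in $[a,0)$. For finite $a$,
\begin{align*}
X_k(a,b)&=D_k([a,b))-D_k([a,0))-D_k([0,b)),\\
G(a,b)&=t([a,0))+t([0,b))-t([a,b)).
\end{align*}

\begin{prop}\label{prop:spine}
There are constants $\kappa_k$ with $|\kappa_k|\lesssim k^\nu$ such that for $\ell\ge k^2$,
\[ \Big\|\sup_{a\le0\le b\le\ell}|X_k(a,b)-\kappa_kG(a,b)|\Big\|_p\lesssim k^{\nu+1/2}\ell^{1/4}. \]
\end{prop}

\begin{proof}
\emph{Step 1: marks on the ladder process.} Let $q_j$ be the sum of $f_k(u)-f_k^{[0,\infty)}(u)$ over the vertices $u$ of the right subtrees of bead $j$.

Suppose that such a vertex $u$ gives a nonzero term, in $q_j$ or in $X_k(a,b)$. Then $B(u,k)$ leaves the subtree of $u$, so $\rho(u,x_j)\le k$. Moreover $u\sim v$ for some $v$ with $k/2<\rho(u,v)\le k$. Hence the terms coming from the beads $i-k,\dots,i$ have total absolute value at most $N_k(B(x_i,4k))$. By Lemma~\ref{lem:coinc} this has norm $\lesssim k^{1+\nu}$.

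For $j>2k$, the mark $q_j$ is a fixed function of the beads $j-2k,\dots,j+2k$. Put $\kappa_k=\E q_j/\E Z_j$ for such $j$. The previous bound gives $|\kappa_k|\lesssim k^\nu$. Define
\[ \Psi_k(h)=\max_{i\le h}\Big|\sum_{2k<j\le i}(q_j-\kappa_kZ_j)\Big|+\max_{i\le h}\Big(N_k(B(x_i,4k))+|\kappa_k|\sum_{j=(i-k)^+}^iZ_j\Big). \]
Group the indices $j$ into runs of length $k$. The sums of $q_j-\kappa_kZ_j$ over the runs are centered, have norm $\lesssim k^{1+\nu}$, and form six independent sequences when taken modulo $6$. Apply the Doob and Marcinkiewicz--Zygmund inequalities to each sequence. Incomplete runs and the second maximum are controlled by the maximum of $O(h/k)$ variables of norm $\lesssim k^{1+\nu}$. Therefore
\begin{equation}\label{eq:Psi}
\|\Psi_k(h)\|_p\lesssim k^{1+\nu}(h/k)^{1/2},\qquad h\ge k.
\end{equation}

\emph{Step 2: stopping.} Let $J$ be the largest $j$ such that $x_j\ge a$ and the right subtrees of the beads $0,\dots,j$ lie in $[0,b)$, with $J=-1$ if there is none.

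Beads $j>J+1$ contribute neither to $X_k$ nor to $G$. A bead with $2k<j\le J-k$ contributes exactly $q_j$ to $X_k$ and $Z_j$ to $G$, because all vertices within distance $k$ of it descend from $x_J$. The remaining beads are covered by three windows of $k+1$ consecutive indices. Thus
\begin{equation}\label{eq:stop}
|X_k(a,b)-\kappa_kG(a,b)|\le3\Psi_k(h)\qquad\text{if }h\ge2k\vee(J+1).
\end{equation}
If $b\le\ell$ then $J+1\le J_\ell$, and $J_\ell/\sqrt\ell$ has uniformly exponential tails. Splitting according to its dyadic size, we conclude by~\eqref{eq:Psi} and H\"older's inequality.
\end{proof}

\subsection{Approximation by independent blocks}
For constants $\alpha_k$ to be chosen below, let
\begin{align*}
A_k(I)&=D_k(I)+\kappa_kt(I)-m_k|I|-\alpha_kS(I),\\
F_k(I)&=\sum_{u\in I}(f_k(u)-m_k)-\alpha_kS(I).
\end{align*}
We write $A_k(\ell)$ for $A_k([0,\ell))$, and similarly for other functions of intervals. We also put $A^K=\sum_{k\in\cK(K)}A_k$ and $F^K=\sum_{k\in\cK(K)}F_k$.

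The variable $A_k(I)$ depends only on the sticks in $I$, while $F_k$ is centered and additive. When $[a,b)$ is cut at $0$, the defect of additivity of $A_k$ is $X_k(a,b)-\kappa_kG(a,b)$. Taking $a=-\infty$ in Proposition~\ref{prop:spine} gives
\begin{equation}\label{eq:AF}
\|F_k(I)-A_k(I)\|_p\lesssim k^{\nu+1/2}|I|^{1/4},\qquad|I|\ge k^2.
\end{equation}

\begin{prop}\label{prop:blocks}
The constants $\alpha_k$ can be chosen with $|\alpha_k|\lesssim k^\nu$ and so that the following holds. For $L\ge k^2$, $m\ge1$ and $I_i=[iL,(i+1)L)$,
\begin{equation}\label{eq:blocks}
\Big\|F_k(mL)-\sum_{i=0}^{m-1}\bar A_k(I_i)\Big\|_p\lesssim k^\nu\sqrt{mL}\,(k^2/L)^{1/4}.
\end{equation}
For every $\ell$ we have $\|F_k(\ell)\|_p\lesssim k^\nu(\sqrt\ell+k)$. The limits $\Gamma(k,k')=\lim_\ell\ell^{-1}\E[F_k(\ell)F_{k'}(\ell)]$ exist, and for $k'\le k\le\sqrt L$,
\begin{equation}\label{eq:cov}
\begin{aligned}
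\big|L^{-1}\E[F_k(L)F_{k'}(L)]-\Gamma(k,k')\big|&\lesssim(kk')^\nu(k^2/L)^{1/4},\\
\big|L^{-1}\E[F_k(L)S_L]\big|&\lesssim k^\nu(k^2/L)^{1/4}.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
The left side of~\eqref{eq:blocks} does not depend on $\alpha_k$, and by~\eqref{eq:AF} we may replace $F_k(mL)$ by $\bar A_k(mL)$. Halve the list of $m$ blocks repeatedly. Round $i$ creates at most $2^i$ independent centered defects, each of norm $\lesssim k^{\nu+1/2}(mL/2^i)^{1/4}$. By the Marcinkiewicz--Zygmund inequality, their sum has norm $\lesssim2^{i/4}k^{\nu+1/2}(mL)^{1/4}$. Summing over $2^i\le2m$ gives~\eqref{eq:blocks}.

Take $\alpha_k=0$ for the moment. For $\ell\le k^2$, the bounds~\eqref{eq:Nint} and~\eqref{eq:mk} give $\|F_k(\ell)\|_p\lesssim k^{1+\nu}$. The bound for all $\ell$ follows from~\eqref{eq:blocks} with $L=k^2$.

By~\eqref{eq:blocks} and independence of the blocks, every accumulation point of $\ell^{-1}\E[F_k(\ell)F_{k'}(\ell)]$ is within $O((kk')^\nu(k^2/L)^{1/4})$ of the value at $\ell=L$. So the limit exists, with this rate. The same argument applies to $\ell^{-1}\E[F_k(\ell)S_\ell]$. Define $\alpha_k$ as the limit of this sequence divided by $\sigma^2$. Then $|\alpha_k|\lesssim k^\nu$, and the preceding arguments remain valid with this choice.
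\end{proof}

\subsection{The conditioned tree}

\begin{prop}\label{prop:cond}
Fix $m\ge2$ and let $I_i=[\lfloor in/m\rfloor,\lfloor(i+1)n/m\rfloor)$. For every $x>0$,
\[ \lim_{\eps\to0}\limsup_{n\to\infty}\max_{K\le\eps\sqrt n}\P_n\Big(\Big|R^K(T_n)-c_Kn+\sum_{i=0}^{m-1}A^K(I_i)\Big|>x\phi_n\Big)=0. \]
\end{prop}

\begin{proof}
Since $t(T_n)=1$ and $S(T_n)=-1$, we have $A^K(T_n)=c_Kn-R^K(T_n)+O(n^{1/4})$. Cut the list $T_n$ at the $m$ vertices where the intervals $I_i$ begin. The last piece followed by the first piece forms one of the $I_i$. No tree is grafted at that junction, so $A^K$ is exactly additive there. Hence $A^K(T_n)-\sum_iA^K(I_i)$ is a sum of $m$ defects, each at a uniform vertex of $T_n$.

Fix one of these vertices. Let $\Delta_k$ be the largest absolute defect of $A_k$ at this vertex, over all subintervals of the list $T_n$. Put $h_0=\lceil\eps^{-1/6}\sqrt n\rceil$. Let $E$ be the event that the vertex has height less than $h_0$, and that at most $n/2$ vertices lie within distance $4K$ of its ancestral line. By convergence to the continuum random tree, the height divided by $\sqrt n$ is tight, and the distance from a second uniform vertex to the ancestral line, divided by $\sqrt n$, has a positive limit in law. So $\limsup_n\max_K\P_n(E^c)\to0$ as $\eps\to0$.

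Let $T^h$ be the tree formed by the beads $0,\dots,h$, pointed at $0$. It equals a given pointed tree $(\mathsf t,u)$, with $u$ at height $h$, with probability $\P(\tau=\mathsf t)$. Together with~\eqref{eq:stop}, this gives for small $\eps$
\[ \E_n[\Delta_k;E]\le\frac3{n\P(|\tau|=n)}\sum_{h<h_0}\E\big[\Psi_k(h_0);\ T^h\in E,\ |T^h|=n\big]. \]
Condition on the beads truncated at distance $4K$ from the ancestral line. This determines $\Psi_k(h_0)$ and the event $\{T^h\in E\}$. The vertices at distance exactly $4K$ are the roots of independent copies of $\tau$. So on that event, (L2) bounds the conditional probability of $|T^h|=n$ by $O(1/n)$. By (L1) and~\eqref{eq:Psi},
\[ \E_n[\Delta_k;E]\lesssim n^{-1/2}h_0^{3/2}k^{\nu+1/2}\lesssim\eps^{-1/4}n^{1/4}k^{\nu+1/2}. \]
The sum over $k\in\cK(K)$ is $O(\eps^{3/4}\phi_n)$ if $d=5$, and $o(\phi_n)$ if $d\ge6$.
\end{proof}

\section{Convergence of the macroscopic intersections}

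In this section $d\in\{5,6\}$, and $\cF_n$ is either $T_n$ or the unconditioned forest $\cF([0,n))$. Distances between different trees are infinite. We have
\begin{equation}\label{eq:pairs}
\E\#\{(u,v)\in\cF_n^2:\rho(u,v)=r\}\lesssim n(1+r).
\end{equation}
For the forest this follows from Lemma~\ref{lem:vol}, and for $T_n$ it is a theorem of Devroye and Janson~\cite{DJ}.

In both cases the rescaled Lukasiewicz path and height process converge jointly~\cite{Duq,DLG}. For the forest, $\mathbf e$ is replaced by a Brownian motion on $[0,1]$ reflected at its infimum, and $\rho_\infty=\infty$ between different excursions. We define $\beta(a,b)$ for $b<\infty$ by~\eqref{eq:beta} in this case too. Let $\mathcal H$ be the $\sigma$-field of the limiting Lukasiewicz path.

\subsection{The limit object}
For pairs $s<t$ and $s'<t'$, let $r$ and $r'$ be the lengths of the two geodesics in the limiting forest, and let $o$ be the length of their intersection. If $o>0$ then, after possibly exchanging $s'$ and $t'$,
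\begin{equation}\label{eq:det}
rr'-o^2\ge\tfrac12(r\wedge r')(r+r'-2o)=\tfrac12(r\wedge r')\big(\rho_\infty(s,s')+\rho_\infty(t,t')\big).
\end{equation}

\begin{lemma}\label{lem:beta}
The limit~\eqref{eq:beta} exists in $L^2$ given $\mathcal H$. With $C_Q=(2\pi)^{-d}/\det Q$,
\begin{multline}\label{eq:poscov}
\Cov\big(\beta(a,b),\beta(a',b')\mid\mathcal H\big)\\
=C_Q\int\one(a<r\le b,\,a'<r'\le b')\big[(rr'-o^2)^{-d/2}-(rr')^{-d/2}\big]\d s\,\d t\,\d s'\,\d t'.
\end{multline}
In particular the integrand is non-negative.
\end{lemma}

\begin{proof}
The conditional mean of $p_\delta(W_s-W_t)p_{\delta'}(W_{s'}-W_{t'})$ is $C_Q((r+\delta)(r'+\delta')-o^2)^{-d/2}$. It increases as $\delta,\delta'\downarrow0$. By~\eqref{eq:pairs} and Fatou's lemma, $\iint\rho_\infty^{-d/4}<\infty$ almost surely. By~\eqref{eq:det}, the limit is therefore integrable on $\{r>a,r'>a'\}$. Both claims follow by monotone convergence.
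\end{proof}

\subsection{Reduction to pairs}
Let $1\le M\le k/8$. The next definitions apply in $\cT$ and in $\cF_n$. Put $\chi(u)=\one(\mathsf r(u)>M)$. Call $v$ a \emph{partner} of $u$ if $v<u$, $v\sim u$ and $k/2<\rho(u,v)\le k$. Let
\[ g_k(u)=\chi(u)\sum_{v\text{ partner of }u}\chi(v). \]

\begin{lemma}\label{lem:fg}
In $\cT$ we have $\E|f_k(0)-g_k(0)|\lesssim k^{2-d/2}(M/k+M^{-1/2})$. If $k/\sqrt n\to\eps>0$, the same bound holds on average over the vertices of $\cF_n$, with a constant depending on $\eps$.
\end{lemma}

\begin{proof}
Call a partner $v$ of $u$ \emph{bad} in two cases. The first is that $\rho(u,v)$ is within $M$ of $k/2$ or of $k$. The second is that some $w\in B(u,2k)$ with $w\sim u$ is further than $M/2$ from both $u$ and $v$.

Suppose that $u$ has a partner $v$ which is not bad. The visits to $V(u)$ in $B(u,2k)$ then form two clusters of diameter at most $M$, one around $u$ and one around $v$. In the second cluster only the first vertex has $\chi=1$, and this vertex is a partner of $u$. So $g_k(u)=\chi(u)=f_k(u)$. In every case, $f_k(u)$ and $g_k(u)$ lie between $0$ and the number of partners. Hence $|f_k(u)-g_k(u)|$ is at most the number of bad partners.

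By~\eqref{eq:conc} and Lemma~\ref{lem:vol} or~\eqref{eq:pairs}, the first case has mean $\lesssim kM\cdot k^{-d/2}$. In the second case, apply~\eqref{eq:conc} to the two longest legs of the tripod spanned by $u,v,w$. Given the tree, the probability of $u\sim v\sim w$ is then
\[ \lesssim k^{-d/2}\big(\rho(u,w)^{-d/2}+\rho(v,w)^{-d/2}\big). \]
In $\cT$, sum over $v$ and $w$ using Lemma~\ref{lem:vol} and the Cauchy--Schwarz inequality, after shifting $v$ to $0$ for the second term. This gives $k^{2-d/2}\sum_{r>M/2}r^{1-d/2}\lesssim k^{2-d/2}M^{-1/2}$. In $\cF_n$, use~\eqref{eq:pairs} and the fact that the remaining vertex has at most $n\asymp k^2$ positions.
\end{proof}

\begin{prop}\label{prop:macro}
If $k/\sqrt n\to\eps>0$, then $n^{d/4-2}D_k(\cF_n)\Rightarrow c^2\beta(\eps/2,\eps)$. The convergence holds jointly for finitely many such sequences, together with the rescaled Lukasiewicz path and height process.
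\end{prop}

\begin{proof}
Constants may depend on $\eps$. Since $c_M\to c$, Lemma~\ref{lem:fg} reduces the claim to the convergence of $n^{d/4-2}\sum_ug_k(u)$ to $c_M^2\beta(\eps/2,\eps)$ for fixed $M$.

\emph{Step 1: smoothing.} Let $\psi$ be the probability on $\Z^d$ proportional to $p_\delta(n^{-1/4}\,\cdot)$. The proportionality factor is $(1+o(1))n^{-d/4}$. For $v<u$ with $k/2<\rho(u,v)\le k$, put
\[ U(u,v)=\chi(u)\chi(v)\big(\one(u\sim v)-\psi(V(u)-V(v))\big). \]
Fix the forest and $\zeta<\eps/4$. We bound $\E[U(u,v)U(u',v')]$.

Suppose first that one of the two geodesics, say $[u,v]$, has at least $\zeta\sqrt n$ edges outside the other. All but $8M$ of these edges affect none of the four factors $\chi$. Integrate their steps first, using~\eqref{eq:grad}, and then use~\eqref{eq:conc} for $[u',v']$. This gives the bound $O(\sqrt\delta\,\zeta^{-(d+1)/2}n^{-d/2})$.

Otherwise the geodesics overlap. After possibly exchanging $u'$ and $v'$, their symmetric difference has $\rho(u,u')+\rho(v,v')\le2\zeta\sqrt n$ edges. One geodesic contains at least half of these edges. Apply~\eqref{eq:conc} to those edges and then to the other geodesic. This gives the bound
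\[ O\big(n^{-d/4}(1+\rho(u,u'))^{-d/4}(1+\rho(v,v'))^{-d/4}\big). \]
Thus the conditional $L^2$ norm of $\sum U(u,v)$ is
\[ \lesssim\delta^{1/4}\zeta^{-(d+1)/4}n^{2-d/4}+n^{-d/8}\sum_{\rho(u,u')\le2\zeta\sqrt n}(1+\rho(u,u'))^{-d/4}. \]
By~\eqref{eq:pairs}, the last term has mean $\lesssim(\zeta n)^{2-d/4}$. So $n^{d/4-2}\sum U(u,v)$ tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$.

\emph{Step 2: averaging $\chi$.} We claim that $n^{-1}\sum_{u<xn}\chi(u)\to c_Mx$ in probability, uniformly in $x\le1$. If $u$ has $M$ ancestors among the $L$ preceding sticks, then $\chi(u)$ is determined by these sticks and $\omega_u$. Under $\P$ this event has probability tending to $1$ as $L\to\infty$. The claim for the forest follows from the law of large numbers for functions of $L+1$ consecutive sticks. By (L3), that law of large numbers also holds under $\P_n$ on cyclic intervals of length at most $n/2$. This gives the claim for $T_n$.

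\emph{Step 3: the smoothed sum.} It remains to study, for fixed $\delta$,
\[ n^{-2}\sum_{v<u}\chi(u)\chi(v)\one(k/2<\rho(u,v)\le k)\,p_\delta\big(n^{-1/4}(V(u)-V(v))\big). \]
In the last two factors, move $u$ and $v$ to the nearest points of a grid of mesh $n/j$. The error vanishes in probability as $n\to\infty$ and then $j\to\infty$. Indeed, the height process is tight, the conditional variance of $V(u)-V(u')$ is $O(\rho(u,u'))$, the function $p_\delta$ is bounded and Lipschitz, and the limiting indicator is almost everywhere continuous.

For fixed $j$, Step 2 and the multivariate central limit theorem give convergence to $c_M^2$ times a Riemann sum for the integral in~\eqref{eq:beta}. Let $j\to\infty$ and then $\delta\to0$. Every step holds jointly for several sequences $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}

\subsection*{Step 1: the counterterm}
Let $\ell=Tk^2$ with $T$ a fixed integer. Taking expectations in~\eqref{eq:AF} and using $\E t(\ell)\lesssim\sqrt\ell$, we get
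\[ \sqrt k\,m_k=\frac{\E D_k(\ell)}{Tk^{3/2}}+O(T^{-1/2}). \]
As $k\to\infty$, the fraction converges by Proposition~\ref{prop:macro} and~\eqref{eq:Nint}. Since $T$ is arbitrary, $\sqrt k\,m_k$ converges. By~\eqref{eq:mk}, so does $\sqrt K(c_K-c)=\sqrt K\sum_{i\ge1}m_{2^iK}$. Call its limit $c^2C_*$.

\subsection*{Step 2: convergence}
For $K=\lfloor\eps\sqrt n\rfloor$ write
\[ R_n-cn=\big(R^K(T_n)-c_Kn\big)-\Big(\sum_{i\ge1}D_{2^iK}(T_n)-(c_K-c)n\Big). \]
The number of nonzero terms in the sum is tight, because the diameter of $T_n$ has order $\sqrt n$. By Proposition~\ref{prop:macro} and Step 1, the second bracket divided by $n^{3/4}$ converges in law to $c^2(\beta(\eps,\infty)-C_*\eps^{-1/2})$. This holds jointly for finitely many $\eps$ and with $H_n$.

For the first bracket, use Proposition~\ref{prop:cond} with $m=2$. Proposition~\ref{prop:blocks} and~\eqref{eq:AF} give $\|A^K(I_i)\|_2\lesssim\sqrt{Kn}\le\sqrt\eps\,n^{3/4}$ under $\P$, and by (L3) the same bound holds under $\P_n$. So the first bracket divided by $n^{3/4}$ vanishes in probability as $n\to\infty$ and then $\eps\to0$.

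The left side does not depend on $\eps$. Hence $\beta(\eps,\infty)-C_*\eps^{-1/2}$ is Cauchy in probability, and the stated convergence follows.

\subsection*{Step 3: non-degeneracy}
By~\cite{Croydon}, almost surely every ball of small radius $r$ in the continuum random tree has mass $O(r^2\log(1/r))$, uniformly in its center. Consider the integral in~\eqref{eq:poscov} over dyadic ranges of $r\le r'$. We omit powers of $\log(1/r)$. Only $o>0$ contributes.

If $r'\le4r$, then~\eqref{eq:det} bounds the integral by a multiple of $r^{-5/2}\cdot r^2\cdot(r^{3/4})^2=r$.

If $r'>4r$, the integrand is $\lesssim(r/r')(rr')^{-5/2}$. Given $(s',t')$, both $s$ and $t$ lie in one of $O(r'/r)$ balls of radius $O(r)$. So the domain has measure $O(r'^2\cdot r'r^3)$, and the integral is $O(r^{3/2}r'^{-1/2})$.

These bounds are summable. Thus $\beta(\eps,\infty)-\E[\beta(\eps,\infty)\mid\mathcal H]$ converges in $L^2$ given $\mathcal H$, and the limit has positive conditional variance by~\eqref{eq:poscov}. It differs from $\Lambda$ by an $\mathcal H$-measurable variable, so $\Lambda$ is not constant. \qed

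\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

From now on $k,k',K$ are powers of two. Put $\Gamma^K=\sum_{k,k'\le K}\Gamma(k,k')$. Sum~\eqref{eq:blocks} over $k\le K$ with $L=K^2$, and let $m\to\infty$. With $e_K=K^{-1/2}\sum_{k\le K}k^{\nu+1/2}$, we obtain
\begin{equation}\label{eq:blockvar}
K^{-1}\|\bar A^K(K^2)\|_2=\sqrt{\Gamma^K}+O(e_K),\qquad K^{-2}\,\E[\bar A^K(K^2)S_{K^2}]=O(e_K).
\end{equation}
Note that $e_K\to0$ if $d\ge7$, and $e_K$ is bounded if $d=6$. In the latter case we need the following result, whose proof is given in Section~\ref{sec:decor}.

\begin{prop}\label{prop:decor}
If $d=6$ and $k'\le k$, then $|\Gamma(k,k')|\lesssim(k'/k)^{1/60}$.
\end{prop}

\subsection*{Step 1: the variance for $d\ge7$}
Since $|\Gamma(k,k')|\lesssim(kk')^{-1/2}$, the sequence $\Gamma^K$ has a finite limit $\gamma^2$. Let $\ell=K^2$. The variable $A^K(\ell)+R^K(\ell)$ is a function of the tree, and $\|R^K(\ell)-R(\ell)\|_2\lesssim\sqrt K$ by~\eqref{eq:Nint}. In view of~\eqref{eq:blockvar}, to get $\gamma>0$ it suffices to show that $\E\Var(R(\ell)\mid\cT)\gtrsim\ell$.

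Choose $j\ge2$ with $\mu(j)>0$, and linearly independent $y_0,y_1$ in the support of $\theta$. Mark $u$ if its subtree is the complete $j$-ary tree of depth $h$, the step to the last leaf is $y_0$ or $y_1$, and all other steps in the subtree equal $y_0$. Marked subtrees are disjoint and have positive density. We use those contained in $[0,\ell)$.

Changing the last step from $y_0$ to $y_1$ cannot decrease $R(\ell)$, since a sibling still occupies the old site. It increases $R(\ell)$ by one unless a vertex outside the subtree visits $V(u)+(h-1)y_0+y_1$. Given that $u$ is marked, the probability of such a visit tends to $0$ as $h\to\infty$, by~\eqref{eq:conc}, Lemma~\ref{lem:vol} and dominated convergence. Fix $h$ so that it is at most $1/2$.

Condition on everything except these last steps, which are then i.i.d. Let $b_u$ be the conditional mean increase caused by the change at $u$. By Bessel's inequality the conditional variance is $\gtrsim\sum b_u^2$. Finally $\E\sum b_u^2\ge(\E\sum b_u)^2/\ell\gtrsim\ell$.

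\subsection*{Step 2: the variance for $d=6$}
Fix $j$ and a power of four $T\ge4^j$, and let $\ell=Tk^2$. By Proposition~\ref{prop:macro} and~\eqref{eq:Nint}, the vector
\[ \ell^{-1/2}\big((D_{2^ik}(\ell))_{0\le i\le j},\,t(\ell),\,S_\ell\big) \]
converges in law and with all moments as $k\to\infty$. From~\eqref{eq:AF} and~\eqref{eq:cov} we have
\begin{align*}
\kappa_k\,\E[4t(\ell)-t(4\ell)]&=\E[D_k(4\ell)-4D_k(\ell)]+O(\sqrt\ell\,T^{-1/4}),\\
\alpha_k\sigma^2&=\ell^{-1}\Cov(D_k(\ell)+\kappa_kt(\ell),S_\ell)+O(T^{-1/4}),\\
\Gamma(k,2^jk)&=\ell^{-1}\Cov(A_k(\ell),A_{2^jk}(\ell))+O((4^j/T)^{1/4}).
\end{align*}
Moreover $\E t(\ell)/\sqrt\ell$ has a positive limit. Since $T$ is arbitrary, the three lines show in turn that $\kappa_k$, $\alpha_k$ and $\Gamma(k,2^jk)$ converge as $k\to\infty$. Call the last limit $\Gamma_j$. By Proposition~\ref{prop:decor},
\[ \Gamma^K/\log_2K\to\Gamma_*:=\Gamma_0+2\sum_{j\ge1}\Gamma_j. \]

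We now show that $\Gamma_*>0$. In the Brownian forest put $v(\eps)=\E\Var(\beta(\eps/2,\eps)\mid\mathcal H)$, and note that $v(1)>0$. Suppose that $\eps^{-2}$ is an integer, and cut $[0,1]$ into intervals of length $\eps^2$. Restrict the integral~\eqref{eq:poscov} to pairs of geodesics in the forest coded by one of these intervals. By Brownian scaling each interval contributes $\eps^2v(1)$ in mean, so $v(\eps)\ge v(1)$.

The conditional covariances~\eqref{eq:poscov} are non-negative, and the limits of the terms $t$ and $S$ are $\mathcal H$-measurable. Hence
\[ \lim_{k\to\infty}\ell^{-1}\Var\Big(\sum_{i=0}^{j-1}A_{2^ik}(\ell)\Big)\ge c^4\sum_{i=0}^{j-1}v(2^i/\sqrt T)\ge jc^4v(1). \]
Letting $T\to\infty$ gives $\sum_{0\le i,i'<j}\Gamma_{|i-i'|}\ge jc^4v(1)$. Dividing by $j$ and letting $j\to\infty$ gives $\Gamma_*\ge c^4v(1)>0$. We set $\gamma^2=\Gamma_*/(2\log2)$.

\subsection*{Step 3: central limit theorem under $\P$}
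Take powers of two $K\asymp\sqrt n/\log n$ and $K_1\asymp\sqrt n/(\log n)^{1/4}$, and fix $x\in(0,1]$. There are $O(\log\log n)$ scales $K<k\le K_1$. By Proposition~\ref{prop:blocks}, they contribute $o(\phi_n)$ to $F^{K_1}(\lfloor xn\rfloor)$ in $L^2$. By the same proposition, the remaining part is within $o(\phi_n)$ of the sum of $\bar A^K$ over $\lfloor xn/K^2\rfloor$ consecutive blocks of length $K^2$.

There are $O(\log^2n)$ blocks, they are i.i.d., and $\|\bar A^K(K^2)\|_6\lesssim K\sum_{k\le K}k^\nu\lesssim\phi_n(\log n)^{-1/2}$. So Lyapunov's condition holds with exponent $6$. By~\eqref{eq:blockvar} and Steps 1 and 2, the sum divided by $\phi_n$ has limiting variance $\gamma^2x$, and its correlation with the Lukasiewicz path vanishes. The two-dimensional invariance principle gives
\begin{equation}\label{eq:clt}
\big(\phi_n^{-1}F^{K_1}(\lfloor xn\rfloor),\ n^{-1/2}S_{\lfloor n\cdot\rfloor}\big)\Rightarrow(\gamma\sqrt x\,\mathcal N,\ \sigma\mathbf B),
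\end{equation}
where $\mathbf B$ is a Brownian motion independent of $\mathcal N$.

\subsection*{Step 4: conditioning}
By~\eqref{eq:pairs},~\eqref{eq:conc} and~\eqref{eq:mk}, both $\E_n[R^{K_1}(T_n)-R_n]$ and $(c_{K_1}-c)n$ are $O(nK_1^{\nu-1})=o(\phi_n)$. So for fixed $m$, Proposition~\ref{prop:cond} shows that
\[ \phi_n^{-1}\Big(R_n-cn+\sum_{i=0}^{m-1}A^{K_1}(I_i)\Big)\to0\quad\text{in $\P_n$-probability.} \]
By~\eqref{eq:AF},~\eqref{eq:clt} and (L3), the sum of the first $m-1$ terms divided by $\phi_n$ converges under $\P_n$ to $\gamma\sqrt{1-1/m}\,\mathcal N$. It does so jointly with the path on $[0,1-1/m]$, whose limit is the restriction of an independent Brownian bridge.

The sticks of the last block have a density bounded uniformly in $m$. So the last term divided by $\phi_n$ vanishes in probability as $n\to\infty$ and then $m\to\infty$. Therefore $(R_n-cn)/\phi_n\Rightarrow\gamma\mathcal N$ jointly with an independent bridge. The excursion $\mathbf e$ is the Vervaat transform of that bridge, which completes the proof. \qed

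\begin{remark}\label{rk:stat}
In $\cT$, the number of sites whose first visit occurs in $[0,n)$ is $cn-\sum_k(F_k(n)+\alpha_kS_n)$. For $d\ge7$, it follows from~\eqref{eq:clt} and~\eqref{eq:mk} that this count satisfies a central limit theorem at scale $\sqrt n$, with variance $\gamma^2+\sigma^2(\sum_k\alpha_k)^2$.
\end{remark}

\section{Proof of Proposition~\ref{prop:decor}}\label{sec:decor}

Let $\lambda$ be the largest power of two with $\lambda^{12}\le k/k'$. Since $\Gamma$ is bounded, we may assume that $\lambda$ is large. We must show that $|\Gamma(k,k')|\lesssim\lambda^{-1/5}$. Put
\[ n=\lambda k^2,\qquad L=k^2/\lambda^2,\qquad M=\lfloor\sqrt k\rfloor, \]
and cut $[0,n)$ into blocks $I_i$ of length $L$. Let $Y_i=\bar A_{k'}(I_i)$ and $Y_i^\perp=Y_i-\E[Y_i\mid S(I_i)]$. By Proposition~\ref{prop:blocks},
\begin{equation}\label{eq:start}
n\Gamma(k,k')=\sum_i\E[Y_iF_k(n)]+O(n\lambda^{-1/4}).
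\end{equation}

\subsection*{Step 1: the small scale is almost orthogonal to the block increments}
Cut $I_0$ into sub-blocks of length $L'=L/\lambda^8$, so that $k'^2/L'\le\lambda^{-14}$. On the $j$th sub-block, let $Y'_j$ be $\bar A_{k'}$ minus its linear projection on the increment of $S$. Put $Y'=\sum_jY'_j$. By~\eqref{eq:blocks} and~\eqref{eq:cov}, $\|Y_0-Y'\|_2\lesssim\lambda^{-3}\sqrt L$.

The variable $Y_0'$ is orthogonal to $1$ and to $S_{L'}$, so $|\E[Y'_0e^{itS_{L'}}]|\lesssim t^2L'^{3/2}$. Fourier inversion on the lattice carrying $S_L$ gives, uniformly in $z$,
\[ |\E[Y';S_L=z]|\lesssim\frac L{L'}\,L'^{3/2}\int t^2e^{-c_0Lt^2}\d t\lesssim\lambda^{-4}. \]
Sum this over $|z|\le\lambda^2\sqrt L$, and use the Cauchy--Schwarz and Chebyshev inequalities for the other $z$. We get $\|\E[Y'\mid S_L]\|_1\lesssim\lambda^{-2}\sqrt L$. The inequality $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ then gives $\|\E[Y_0\mid S_L]\|_2\lesssim\lambda^{-2/3}\sqrt L$. The blocks are independent, so we may replace $Y_i$ by $Y_i^\perp$ in~\eqref{eq:start}.

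\subsection*{Step 2: the large scale as a sum over pairs}
Let $\Phi=\sum_{0\le u<n}g_k(u)$, computed in $\cT$. By~\eqref{eq:Nint}, both $\Phi$ and $\sum_{0\le u<n}f_k(u)$ have $L^4$ norm $\lesssim\lambda k$. By Lemma~\ref{lem:fg}, their difference has $L^1$ norm $\lesssim\lambda k^{3/4}$. So its $L^2$ norm is $\lesssim\lambda k^{11/12}\le\lambda^{-1/2}\sqrt n$. Since $Y_i^\perp$ is orthogonal to $1$ and to $S_n$, it remains to prove that for each $i$,
\begin{equation}\label{eq:goal}
|\E[Y_i^\perp\Phi]|\lesssim\lambda^{-1/5}L.
\end{equation}

\subsection*{Step 3: perturbation of one block}
Shift the indices so that $I_i=[0,L)$. Resample the sticks of this block conditionally on $S_L$, and let $\Phi'$ be the new value of $\Phi$. Both versions have law $\P$, and $\E[Y_i^\perp\Phi']=0$. Let $\cG$ be generated by the two trees and by the steps in the two versions of the block. Put $\Delta=\E[\Phi-\Phi'\mid\cG]$. Then $\E[Y_i^\perp\Phi]=\E[Y_i^\perp\Delta]$ and $\|\Delta\|_2\lesssim\lambda^2\sqrt L$. We will show that
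\begin{equation}\label{eq:Delta}
\|\Delta\|_1\lesssim\lambda^{-2/5}\sqrt L.
\end{equation}
This implies~\eqref{eq:goal}: split according to whether $|Y_i^\perp|\le\lambda^{1/5}\sqrt L$, and recall that $\|Y_i^\perp\|_p\lesssim\sqrt L$ for every $p$.

Let $s_*$ be the lower of the minima of the two paths on $[0,L]$. The paths agree from time $L$ on, so they first go below $s_*$ at the same time $b>L$. The vertices outside $[0,b)$ have the same parents in both versions, and they form a subtree. The interval $[L,b)$ consists of $S_L-s_*+1$ independent copies of $\tau$, which we call the \emph{mobile} trees.

Let $\cZ$ consist of $[0,L)$, the roots of the mobile trees, and the ancestors of $0$ up to the parent of $b$. This set is connected in both versions. The two labelled trees differ only in edges inside $\cZ$. The parent of $b$ is the first $x_j$ with $Z_1+\dots+Z_j>-s_*$. Together with Lemma~\ref{lem:vol}, this gives $\|\max_{u\in\cZ}\rho(0,u)\|_p\lesssim\sqrt L$ in both versions.

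Put $r=\lambda^{1/20}\sqrt L$, so that $M\le r=\lambda^{-19/20}k$. Consider the event that, in both versions, $\cZ\subset B(0,r)$ and
\[ \#\{v:jr\le\rho(0,v)<(j+1)r\}\le\lambda^{1/20}(j+1)r^2\qquad\text{for }0\le j\le2k/r. \]
By Lemma~\ref{lem:vol}, its complement has probability $O(\lambda^{-p})$ for every $p$, and so it is negligible in~\eqref{eq:Delta}. We work on this event, where distances in the two versions differ by at most $2r$.

The difference $\Phi-\Phi'$ is a sum over pairs of vertices. A geodesic counted in either version has at least $k/4$ edges outside $\cZ$ and outside the $M$-balls around its ends. By~\eqref{eq:conc}, each pair thus contributes $O(k^{-3})$ to $\Delta$.

(i) Pairs with an end in $B(0,2r)$, in either version, contribute $\lesssim\lambda^{1/10}r^2k^2\cdot k^{-3}=\lambda^{-4/5}\sqrt L$.

For every other pair $\{u,v\}$, the factors $\chi$ are the same in both versions. The geodesic is also the same, unless one end, say $u$, lies in a mobile tree that does not contain $v$. Only vertices $u$ at depth at most $k$ in their mobile tree matter, and their expected number is $\lesssim k\sqrt L$. For such a pair, $\rho(u,v)$ differs by at most $r$ from $\rho(0,v)$ plus the depth of $u$.

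(ii) Given $u$, there are $\lesssim\lambda^{1/20}kr$ vertices $v$ with $\rho(u,v)$ within $2r$ of $k/2$ or of $k$. These pairs contribute $\lesssim k\sqrt L\cdot\lambda^{1/20}kr\cdot k^{-3}=\lambda^{-9/10}\sqrt L$ in mean.

(iii) The remaining pairs that matter satisfy $k/2<\rho(u,v)\le k$ in both versions. There are $\lesssim\lambda^{1/20}k^2$ of them for each $u$. The two values of $V(u)-V(v)$ differ only through the displacements inside $\cZ$. Given the two trees, these displacements have mean absolute value $\lesssim\sqrt r$. Apply~\eqref{eq:grad} to the common edges outside $\cZ$ and the two $M$-balls. Each pair then contributes $\lesssim\sqrt r\,k^{-7/2}$ in mean. The total is $\lesssim k\sqrt L\cdot\lambda^{1/20}k^2\cdot\sqrt r\,k^{-7/2}=\lambda^{-17/40}\sqrt L$.

Adding (i)--(iii) proves~\eqref{eq:Delta}, and hence Proposition~\ref{prop:decor}. \qed

\begin{thebibliography}{99}
\bibitem{Aldous} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.}, 21:248--289, 1993.
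\bibitem{BH} T.~Bai and Y.~Hu. Central limit theorem for the range of critical branching random walk. arXiv preprint, 2025.
\bibitem{Croydon} D.~Croydon. Volume growth and heat kernel estimates for the continuum random tree. \emph{Probab. Theory Related Fields}, 140:207--238, 2008.
\bibitem{DJ} L.~Devroye and S.~Janson. Distances between pairs of vertices and vertical profile in conditioned Galton--Watson trees. \emph{Random Structures Algorithms}, 38:381--395, 2011.
\bibitem{Duq} T.~Duquesne. A limit theorem for the contour process of conditioned Galton--Watson trees. \emph{Ann. Probab.}, 31:996--1027, 2003.
\bibitem{DLG} T.~Duquesne and J.-F. Le~Gall. Random trees, L\'evy processes and spatial branching processes. \emph{Ast\'erisque}, 281, 2002.
\bibitem{JO} N.~Jain and S.~Orey. On the range of random walk. \emph{Israel J. Math.}, 6:373--380, 1968.
\bibitem{JP} N.~Jain and W.~Pruitt. The range of transient random walk. \emph{J. Analyse Math.}, 24:369--393, 1971.
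\bibitem{Janson} S.~Janson. Asymptotic normality of fringe subtrees and additive functionals in conditioned Galton--Watson trees. \emph{Random Structures Algorithms}, 48:57--101, 2016.
\bibitem{LG} J.-F. Le~Gall. Propri\'et\'es d'intersection des marches al\'eatoires I. \emph{Comm. Math. Phys.}, 104:471--507, 1986.
\bibitem{LGLJ} J.-F. Le~Gall and Y.~Le~Jan. Branching processes in L\'evy processes: the exploration process. \emph{Ann. Probab.}, 26:213--252, 1998.
\bibitem{LL1} J.-F. Le~Gall and S.~Lin. The range of tree-indexed random walk. \emph{J. Inst. Math. Jussieu}, 15:271--317, 2016.
\bibitem{LL2} J.-F. Le~Gall and S.~Lin. The range of tree-indexed random walk in low dimensions. \emph{Ann. Probab.}, 43:2701--2728, 2015.
\bibitem{Rosen} J.~Rosen. Renormalization and limit theorems for self-intersections of superprocesses. \emph{Ann. Probab.}, 20:1341--1368, 1992.
\bibitem{SS1} E.~Schertzer and F.~Simatos. Height and contour processes of Crump--Mode--Jagers forests (I): general distribution and scaling limits in the case of short edges. arXiv 1506.03192.
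\bibitem{SS2} E.~Schertzer and F.~Simatos. Height and contour processes of Crump--Mode--Jagers forests (II): the Bellman--Harris universality class. arXiv preprint, 2018.
\bibitem{Sid} A.~Sidorenko. A partially ordered set of functionals corresponding to graphs. \emph{Discrete Math.}, 131:263--277, 1994.
\bibitem{Spitzer} F.~Spitzer. \emph{Principles of random walk}. Springer, second edition, 1976.
\bibitem{Zhu} Q.~Zhu. On the critical branching random walk III: the critical dimension. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57:73--93, 2021.
\end{thebibliography}
\end{document}
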